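\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.3cm,right=3.3cm,top=3cm,bottom=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[$\beta$-numbers and rectifiability in Banach spaces]
{Jones's $\beta$-numbers, Integral Menger Curvature and Rectifiability
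of $n$-dimensional Measures in Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponents $p$ for which the rectifiable Reifenberg theorem holds in a
Banach space. In every dimension $n$, summability of the $p$-th powers of Jones's
$\beta$-numbers yields rectifiability and uniform packing estimates if and only if the space
has an equivalent $p$-smooth norm. In particular, a power gain $p>1$ is possible exactly in the
superreflexive spaces. Edelen, Naber and Valtorta had obtained such a gain for $n=1$ and in
Hilbert spaces, and had shown that their method breaks down otherwise.

The same condition on the space is necessary and sufficient for the theorem of L\'eger and
Meurer on integral Menger curvature with exponent $p$. No Ahlfors regularity and no lower
bound on the lower density is assumed.
\end{abstract}

\maketitle

\section{Introduction}
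Let $X$ be a separable real Banach space, let $1\le n<\dim X$, and let $\mu$ be a finite Borel
measure on $X$. For $q\ge1$, the distance of $\mu$ from being flat in the ball $B(x,t)$ is
measured by
\[
\beta_q(x,t):=\inf_P\left(\frac1{t^n}\int_{B(x,t)}\left(\frac{d(y,P)}t\right)^q\dd\mu(y)\right)^{1/q},
\]
where $P$ runs through the $n$-dimensional affine planes of $X$. These numbers go back to Jones
\cite{Jones} and David and Semmes \cite{DS}. Let $\Theta^*(x)$ and $\Theta_*(x)$ be the upper and
the lower limit of $t^{-n}\mu(B(x,t))$ as $t\to0$. The norm of $X$ is called \textit{$p$-smooth}
if $\|x+y\|+\|x-y\|\le2+C\|y\|^p$ whenever $\|x\|=1$. Our starting point is the following result
of Edelen, Naber and Valtorta.

\begin{thm*}[\cite{ENV2}]
Suppose that
\begin{equation}\label{hyp}
\Theta^*(x)>0,\qquad \Theta_*(x)<\infty,\qquad\int_0^1\beta_2(x,t)^p\frac{\dd t}t<\infty
\qquad\text{for $\mu$-almost every }x.
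\end{equation}
Then $\mu$ is $n$-rectifiable in each of these cases: $p=1$; $X$ is a Hilbert space and $p=2$;
$n=1$ and the norm of $X$ is $p$-smooth.
\end{thm*}

In the same three cases they prove uniform measure and packing estimates. In Euclidean space
such results are due to Azzam and Tolsa \cite{AT}, Naber and Valtorta \cite{NV}, and
Edelen, Naber and Valtorta \cite{ENV1}. The \textit{power gain}, that is, the possibility of
taking $p>1$, is what makes them applicable to singular sets of geometric equations \cite{NV}.

For $n\ge2$, the theorem gives no power gain in $\ell^r$ or $L^r$ with $r\ne2$. Its proof composes
maps between approximating surfaces, and it needs a perturbation of size $\beta$ to change
lengths only by $O(\beta^p)$. An example in \cite{ENV2} shows that this bi-Lipschitz estimate can
fail for $n\ge2$, even if the norm is uniformly smooth. To our knowledge, it has remained open
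whether the conclusions fail as well. We show that they do not, and that smoothness is
precisely the right hypothesis.

\begin{thm}\label{thmA}
Let $1<p\le2$. Condition \eqref{hyp} implies $n$-rectifiability for all finite Borel measures on
$X$ if and only if $X$ has an equivalent $p$-smooth norm.
\end{thm}

Thus the admissible exponents do not depend on $n$. The packing estimates hold in the same range
(see Theorem \ref{main} for the general statement). For example, we obtain the following discrete
Reifenberg theorem.

\begin{kor}\label{discrete}
Let $X$ have an equivalent $p$-smooth norm, $1<p\le2$. Let $B(s,r_s)$, $s\in S$, be finitely many
disjoint balls with $\diam S\le1$ and $0<r_s\le1$, and let $\mu:=\sum_sr_s^n\delta_s$. If
$\int_{r_s}^2\beta_2(s,t)^p\frac{\dd t}t\le M^{p/2}$ for all $s\in S$, then
$\sum_sr_s^n\le C(n,p,X)(1+M)$.
\end{kor}

There is a parallel result for curvature. Given $x_0,\dots,x_{n+1}\in X$ with diameter $D>0$, let
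$h_i:=d(x_i,\aff(x_0,\dots,x_{i-1}))$ and
\[
\K_p(x_0,\dots,x_{n+1}):=\frac1{D^{n(n+1)}}\prod_{i=1}^{n+1}\Big(\frac{h_i}D\Big)^p,
\qquad \M_p(\mu):=\int\K_p\dd\mu^{n+2},
\]
with $\K_p:=0$ if $D=0$. In Euclidean space, $\prod h_i$ is $(n+1)!$ times the volume of the
simplex, and $\K_2$ is a multiple of one of the integrands in \cite{LW,Meurer}. L\'eger
\cite{Leger} for $n=1$ and Meurer \cite{Meurer} for all $n$ showed that subsets of $\R^N$ with finite
integral Menger curvature are rectifiable. Hahlomaa \cite{Hah} treated $n=1$ in metric spaces,
with a curvature defined by distances alone.

\begin{thm}\label{thmB}
Let $1<p\le2$. Every Borel set $E\subset X$ with $\cH^n(E)<\infty$ and $\M_p(\cH^n|_E)<\infty$ is
$n$-rectifiable if and only if $X$ has an equivalent $p$-smooth norm.
\end{thm}

Let us describe where the ingredients come from. The main idea is taken from \cite{Meurer}, which
builds on \cite{DS,Leger}. One only looks at balls that carry enough mass, and in each of them one
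fixes the approximating plane by a non-degenerate simplex with well chosen vertices. The planes are
glued to a graph over \textit{one} reference plane, and the construction stops when the angle
becomes large. Large angles are then shown to be rare by a Littlewood--Paley inequality for the
graph function. Orthogonality enters only in this last step, and only in an integrated form.
Therefore it can be replaced by martingale type, and the pointwise estimate that fails in
\cite{ENV2} is never needed.

The device of restarting near a plane of lower dimension is from \cite{NV,ENV1}. The link between
smoothness and martingales is Pisier's theorem \cite{Pisier}. For its role in Littlewood--Paley
theory and in affine approximation, see Xu \cite{Xu} and Hyt\"onen and Naor \cite{HN}. Sharp
exponents for curves in $\ell^r$ were found by Badger and McCurdy \cite{BM}.

\medskip
\textbf{Organisation of the paper.}
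Section \ref{sec:main} contains the general statement and some examples, and section
\ref{sec:beta} the estimates on $\beta$-numbers. In section \ref{sec:proof}, the main result is
reduced to a covering theorem and a counterexample. The covering theorem is proven in sections
\ref{sec:graph} and \ref{sec:small}, and the counterexample is constructed in section
\ref{sec:example}. Three auxiliary lemmas are placed in the appendices.

\section{Preliminaries}
\subsection{Basic notation}
The space $X$ and the dimension $n$ are as in the introduction, and $1\le p\le q<\infty$. Balls are
closed. A \textit{measure} is a finite Borel measure on $X$, extended to arbitrary sets by
$\mu(S):=\inf\{\mu(O)\mid O\supset S\text{ open}\}$. A set is \textit{$n$-rectifiable} if, up to an
$\cH^n$-null set, it is covered by countably many Lipschitz images of subsets of $\R^n$. A measure
is $n$-rectifiable if it vanishes outside such a set and is absolutely continuous with respect to
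$\cH^n$. We write
\[
\delta(x,t):=\frac{\mu(B(x,t))}{t^n},\qquad
J_\lambda(x;a,b):=\int_a^b\beta_q(x,t)^p\,\one_{\{\delta(x,t)\ge\lambda\}}\frac{\dd t}t .
\]
Directly from the definition, we have
\begin{equation}\label{mono}
\beta_q(x,t)\le(t'/t)^{1+n/q}\beta_q(x',t')\qquad\text{if }B(x,t)\subset B(x',t').
\end{equation}
The space $\R^n$ carries the maximum norm $|\cdot|$. For a cube $Q\subset\R^n$, we denote by
$\ell(Q)$ its side length, by $|Q|$ its volume and by $\lambda Q$ the concentric cube with side
length $\lambda\ell(Q)$.

\subsection{Sections and simplices}
Let $\pi:X\to\R^n$ be linear with $\|\pi\|\le1$. A \textit{section} is an affine map $a:\R^n\to X$
with $\pi\circ a=\mathrm{id}$. Its linear part is denoted by $Da$. Every $y$ in the plane
$P=a(\R^n)$ satisfies $y=a(\pi y)$, and so
\begin{equation}\label{vertical}
\|x-a(\pi x)\|\le(1+\|Da\|)\,d(x,P)\qquad\text{for all }x\in X.
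\end{equation}

\begin{lem}\label{simplex}
Let $u_0,\dots,u_n\in\R^n$ satisfy $|u_i-u_0|\le K\ell$ and
$d(u_i,\aff(u_0,\dots,u_{i-1}))\ge\rho\ell$ for $i\ge1$. There are $c,C>0$, depending only on
$n,K,\rho$, with the following property. If $|v_i-u_i|\le c\ell$ for all $i$, then the $v_i$ are
affinely independent, and every affine map $a:\R^n\to X$ satisfies
\[
\|Da\|\le C\ell^{-1}\max_i\|a(v_i)-a(v_0)\|.
\]
\end{lem}
\begin{proof}
The matrix with columns $(u_i-u_0)/\ell$ has entries bounded by $K$ and determinant of modulus at
least $\rho^n$. For small $c$, the corresponding determinant for the $v_i$ has modulus at least
$\rho^n/2$. Cramer's rule bounds the inverse of that matrix.
\end{proof}

\subsection{Martingale type}
A \textit{dyadic martingale} is a finite martingale $f_0=0,f_1,\dots,f_N:[0,1)\to X$ with respect to
the dyadic filtration. We set $d_k:=f_k-f_{k-1}$.

\begin{dfn}
The space $X$ has \textit{martingale type $p$} with constant $T\ge1$ if every dyadic martingale
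satisfies $\|f_N\|_{L^p}^p\le T^p\sum_k\|d_k\|_{L^p}^p$.
\end{dfn}

Every space has martingale type $1$, and no non-zero space has martingale type $p>2$. By Pisier
\cite{Pisier}, $X$ has martingale type $p\in(1,2]$ if and only if it has an equivalent $p$-smooth
norm, and this holds for some $p>1$ if and only if $X$ is superreflexive.

\section{Martingale type and rectifiability}\label{sec:main}
\subsection{Main result}
\begin{thm}\label{main}
Let $1\le p\le q<\infty$ and $1\le n<\dim X$. The following are equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item $X$ has martingale type $p$.
\item There are constants $C',C''$ with this property. Let $\mu$ be a measure, $M,R>0$,
$S\subset X$ with $\diam S\le R$, and $r:S\to[0,R]$. Suppose that
\begin{equation}\label{hypM}
J_M(s;r(s),2R)\le M^{p/q}\qquad\text{for all }s\in S.
\end{equation}
Then there are a countable set $S'\subset S$ and an $n$-rectifiable Borel set $\Gamma$, empty if
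$r>0$ on $S$, such that
\[
\cH^n(\Gamma)+\sum_{s\in S'}r(s)^n\le C'R^n,\qquad
\mu\Big(S\setminus\Big(\Gamma\cup\bigcup_{s\in S'}B(s,r(s))\Big)\Big)\le C''MR^n.
\]
\item A measure $\mu$ is $n$-rectifiable whenever $\mu$-almost every $x$ satisfies $\Theta^*(x)>0$,
$\Theta_*(x)<\infty$ and $J_\lambda(x;0,1)<\infty$ for all $\lambda>0$.
\item A measure $\mu$ is $n$-rectifiable whenever $0<\Theta^*<\infty$ holds $\mu$-almost everywhere
and $\M_p(\mu)<\infty$.
\end{enumerate}
If \textup{(i)} holds with constant $T$, one can take $C'=C(n)$ and $C''=C(n,p,q)T^q$.
\end{thm}

Condition \eqref{hypM} involves only the balls with $\delta\ge M$. No assumption on densities is made
in (ii).

\subsection{Examples of admissible spaces}
For $1<r<\infty$, the spaces $\ell^r$, $L^r(0,1)$ and the Schatten class $S_r$ are
$\min\{r,2\}$-smooth \cite{BCL}. They contain $\ell^r$, so they have no larger martingale type.
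Hence (ii)--(iv) hold in these spaces exactly for $p\le\min\{r,2\}$. In a space which is not
superreflexive, such as $\ell^1$ or $c_0$, they hold only for $p=1$.

Statement (ii) also gives information in finite dimensions. For $N\ge8$, the space $\ell_\infty^N$
is $e$-isomorphic to $\ell_r^N$ with $r=\log N$. There we have
$\|x+y\|^2+\|x-y\|^2\le2\|x\|^2+2(r-1)\|y\|^2$ \cite{BCL}, and induction gives martingale type $2$
with $T^2\le r-1$. So (ii) holds in $\ell_\infty^N$ for $p=q=2$ with $C''=C(n)\log N$.

\section{$\beta$-numbers}\label{sec:beta}
\subsection{Comparison with integral Menger curvature}
The first lemma is the Banach space counterpart of \cite[Theorems 1.2 and 1.3]{Meurer}.

\begin{lem}\label{betacurv}
Let $\mu(B(x,t))\le C_0t^n$ for all balls, and let $\M_p(\mu)<\infty$. Then, for every $\lambda>0$,
\[
\int_0^\infty\beta_p(x,t)^p\,\one_{\{\delta(x,t)\ge\lambda\}}\frac{\dd t}t<\infty
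\qquad\text{for $\mu$-almost every }x.
\]
\end{lem}
\begin{proof}
Let $B=B(x,t)$ satisfy $\delta(x,t)\ge\lambda$, and let $0<\sigma<1$. If $L$ is an affine subspace of
dimension less than $n$, then $\{y\in B\mid d(y,L)\le\sigma t\}$ is covered by $(9/\sigma)^{n-1}$
balls of radius $2\sigma t$. Its measure is at most $\lambda t^n/2$ for a suitable
$\sigma=\sigma(n,C_0,\lambda)$. Choosing the vertices one after the other, we see that the tuples
$(x_0,\dots,x_n)\in B^{n+1}$ with $h_1,\dots,h_n>\sigma t$ have $\mu^{n+1}$-measure at least
$(\lambda t^n/2)^{n+1}$. Each of them spans an $n$-plane, and so
\[
\int_B\K_p(x_0,\dots,x_n,y)\dd\mu(y)\ge c\,t^{-n(n+1)}\,t^n\beta_p(x,t)^p.
\]
With $\mathcal O(x,t):=\{(x_0,\dots,x_{n+1})\in B^{n+2}\mid\|x_0-x_1\|>\sigma t\}$, it follows that
\[
\beta_p(x,t)^p\,\one_{\{\delta(x,t)\ge\lambda\}}\le\frac C{t^n}\int_{\mathcal O(x,t)}\K_p\dd\mu^{n+2}.
\]
A given tuple belongs to $\mathcal O(x,t)$ only if $\|x_0-x_1\|/2\le t\le\|x_0-x_1\|/\sigma$ and
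$x\in B(x_0,t)$. By Fubini's theorem, the integral of the right hand side with respect to
$\frac{\dd t}t\dd\mu(x)$ is at most $C\M_p(\mu)$.
\end{proof}

For a compact set $E$ and $x\in E$, let $\beta_\infty^E(x,t):=t^{-1}\inf_P\sup_{y\in E\cap B(x,t)}d(y,P)$.
This function is upper semicontinuous.

\begin{lem}\label{curvbeta}
Let $\mu$ be supported in $E$ with $\mu(B(x,t))\le C_0t^n$ for all balls. Then
\[
\M_p(\mu)\le C(n,p,C_0)\int\int_0^\infty\beta_\infty^E(x,t)^p\frac{\dd t}t\dd\mu(x).
\]
\end{lem}
\begin{proof}
Let $x_0,\dots,x_{n+1}$ have diameter $D$, and let $y_i$ be points of an $n$-plane with
$\|x_i-y_i\|\le\eta$. We claim that $\prod h_i\le C(n)\eta D^n$. This is trivial for $\eta\ge D$.
Otherwise, equip the span of all these points with a Euclidean norm that is equivalent to the given
one up to a factor $C(n)$. Then $\prod h_i$ is comparable to the length of $\bigwedge_i(x_i-x_0)$.
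Since $\bigwedge_i(y_i-y_0)=0$, the claim follows by multilinearity. For tuples in $E$, we obtain
\[
\K_p(x_0,\dots,x_{n+1})\le C\int_D^{2D}\frac{\beta_\infty^E(x_0,t)^p}{t^{n(n+1)}}\frac{\dd t}t.
\]
Now integrate, using that $t\ge D$ forces $x_1,\dots,x_{n+1}\in B(x_0,t)$.
\end{proof}

\subsection{Approximating planes}
Fix $\pi:X\to\R^n$ with $\|\pi\|\le1$ and constants $K\ge1$, $0<\rho<1$.

\begin{dfn}
A set $W\subset X$ is \textit{spread at scale $\ell$} if every affine hyperplane $H\subset\R^n$
satisfies $\mu(\{x\in W\mid d(\pi x,H)>\rho\ell\})>\ell^n$.
\end{dfn}

\begin{lem}\label{tilt}
There are $c,C>0$, depending only on $n,K,\rho$, such that the following holds. Let $W$ be spread at
scale $\ell$ with $\diam W\le K\ell$. Let $P_1,P_2$ be $n$-planes and $b_1,b_2\le c$ with
\[
\mu(\{x\in W\mid d(x,P_j)>b_j\ell\})\le\ell^n/2\qquad\text{for }j=1,2.
\]
Then $P_j$ is the image of a unique section $a_j$, and we have $\|Da_j\|\le C$ and
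\[
\|Da_1-Da_2\|\le C(b_1+b_2),\qquad\|a_1(u)-a_2(u)\|\le C(b_1+b_2)\big(\ell+d(u,\pi W)\big).
\]
\end{lem}
\begin{proof}
Let $W'$ consist of the points of $W$ that lie within $b_j\ell$ of $P_j$ for both $j$. Then
$\mu(W\setminus W')\le\ell^n$, so $\pi W'$ is not contained in the $\rho\ell$-neighbourhood of any
hyperplane. Hence we can pick $x_0,\dots,x_n\in W'$ successively so that the points $u_i:=\pi x_i$
satisfy the assumptions of Lemma \ref{simplex}.

Choose $y_i\in P_1$ with $\|y_i-x_i\|\le b_1\ell$. By that lemma, the points $\pi y_i$ are affinely
independent. So $\pi$ maps $P_1$ bijectively onto $\R^n$. The inverse $a_1$ satisfies
$a_1(\pi y_i)=y_i$, which gives $\|Da_1\|\le C$. The same applies to $P_2$. By \eqref{vertical}, we
have $\|a_1(u_i)-a_2(u_i)\|\le C(b_1+b_2)\ell$ for all $i$. Apply Lemma \ref{simplex} to $a_1-a_2$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
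In this section we deduce Theorem \ref{main} from the next two theorems, whose proofs fill the
remaining sections.

\begin{thm}\label{crucial}
Let $X$ have martingale type $p$ with constant $T$. There are $\varepsilon=c(n,p,q)/T$ and
$C_1=C_1(n)$ with the following property. Let $\mu$ be a measure, $U\subset X$ with
$\diam U\le R$, and $r:U\to[0,R]$. Suppose that
\begin{equation}\label{A}
J_{\varepsilon^q}(s;r(s),\infty)\le\varepsilon^p\qquad\text{for all }s\in U.
\end{equation}
Then $U$ is covered by
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\item a set $G\subset U$ with $\mu(G)\le C_1R^n$,
\item a set $\cZ\subset\{r=0\}$ whose closure is $n$-rectifiable with $\cH^n(\overline\cZ)\le C_1R^n$,
\item countably many balls $B(s,r(s))$, $s\in U$, with $\sum r(s)^n\le C_1R^n$,
\item countably many sets $U_i\subset U$ with $\diam U_i\le R_i$ and $r\le R_i$ on $U_i$, where
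$R_i>0$ and $\sum R_i^n\le R^n/2$.
\end{enumerate}
\end{thm}

\begin{thm}\label{example}
If $X$ does not have martingale type $p$, there is a compact set $E\subset X$ with
$0<\cH^n(E)<\infty$ and $\cH^n(E\cap B(x,t))\le C_0t^n$ for all balls, which meets every
$n$-rectifiable set in an $\cH^n$-null set and satisfies
\[
\int_E\int_0^\infty\beta_\infty^E(x,t)^p\frac{\dd t}t\dd\cH^n(x)<\infty.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
(i)$\Rightarrow$(ii). Restricting $\mu$ to $\overline S$ preserves \eqref{hypM}. After this,
$B(s,t)$ carries all of $\mu$ for $t\ge R$. On that range, $\beta_q(s,t)$ is a multiple of
$t^{-1-n/q}$ and $\delta(s,t)$ is non-increasing. Hence $J_M(s;r(s),\infty)\le2M^{p/q}$, and
$\mu':=\varepsilon^q(2^qM)^{-1}\mu$ satisfies \eqref{A} on $S$.

Apply Theorem \ref{crucial} to $\mu'$ and $U=S$, then to each of the sets $U_i$, and so on. The
sets from (d) obtained in the $j$-th round satisfy $\sum R_i^n\le2^{-j}R^n$. So the sums over all
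rounds of the quantities in (a), (b) and (c) are at most $2C_1R^n$ each. Let $\Gamma_\infty$ be
the set of points that lie, for every $j$, in the closure of a set $U_i$ of the $j$-th round. This
is a Borel set with $\cH^n(\Gamma_\infty)=0$. Let $\Gamma$ be the union of $\Gamma_\infty$ and all
the sets $\overline\cZ$, and let $S'$ consist of the centres from (c). What remains of $S$ has
$\mu$-measure at most $2^{q+1}C_1\varepsilon^{-q}MR^n$.

A point with $r(s)>0$ lies in no set $\cZ$, and it lies in sets $U_i$ of only finitely many
rounds. So $\Gamma$ is not needed if $r>0$ on $S$.

(ii)$\Rightarrow$(iii). Let $X_0$ be the set of points with the properties listed in (iii). Among
the $n$-rectifiable Borel sets, which are stable under countable unions, choose $\Gamma_0$ with
maximal measure. For $a,R_0>0$, set $M:=10^{-n}a/(2C'')$ and
\[
S:=\{x\in X_0\setminus\Gamma_0\mid\Theta^*(x)>a,\ J_M(x;0,2R_0)\le M^{p/q}\}.
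\]
Let $U\subset S$ with $\diam U\le R\le R_0$. By the maximality of $\Gamma_0$, the set $U$ meets every
$n$-rectifiable Borel set in a $\mu$-null set. Thus (ii) with $r=0$ gives $\mu(U)\le C''MR^n$.
Lemma \ref{density} yields $\mu(S)=0$. Countably many such sets $S$ cover $X_0\setminus\Gamma_0$,
and so $\mu(X\setminus\Gamma_0)=0$.

For the absolute continuity, let $S_j:=\{x\mid\Theta_*(x)<j,\ J_1(x;0,2/j)\le1\}$. These sets cover
$X_0$. Let $U\subset S_j$ with $\diam U\le R\le1/j$. For $s\in U$, choose $r(s)\in(0,R]$ with
$\delta(s,r(s))\le j$. Then (ii) gives $\mu(U)\le(jC'+C'')R^n$. Hence every $\cH^n$-null subset of
$S_j$ is $\mu$-null.

(i)$\Rightarrow$(iv). The closed sets $E_j:=\{x\mid\delta(x,t)\le j\text{ for all }t>0\}$ cover
$\mu$-almost all of $X$. The measure $\nu:=\mu|_{E_j}$ satisfies $\nu(B(x,t))\le j(2t)^n$ for all
balls. By Lemma \ref{density}, applied to $\mu$, the sets
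\[
\{x\in E_j\mid\Theta^*(x)>a,\ \nu(B(x,t))\le\tfrac1210^{-n}at^n\text{ for all }t\le R_0\}
\]
are null. So $\nu$ has positive upper density $\nu$-almost everywhere. By Lemma \ref{betacurv},
$\nu$ satisfies the assumptions of (iii) with $q=p$. We have already derived (iii) from (i) for
every $q\ge p$. Thus $\nu$ is $n$-rectifiable, and so is $\mu$.

(iii)$\Rightarrow$(i) and (iv)$\Rightarrow$(i). Suppose that (i) fails, and let $\mu:=\cH^n|_E$ with
$E$ from Theorem \ref{example}. As for every set of finite $\cH^n$-measure, we have
$0<\Theta^*<\infty$ almost everywhere \cite[2.10.19]{Federer}. Moreover
$\beta_q\le C_0^{1/q}\beta_\infty^E$, and $\M_p(\mu)<\infty$ by Lemma \ref{curvbeta}. So both (iii)
and (iv) fail.
\end{proof}

Theorems \ref{thmA} and \ref{thmB} follow from (iii) with $q=2$, from (iv), and from the example just
used. Corollary \ref{discrete} follows from (ii), because there $\mu(B(s,r_s))=r_s^n$.

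\section{Construction of the Lipschitz graph}\label{sec:graph}
We turn to the proof of Theorem \ref{crucial}. Set $K:=2n+4$. Let $\rho\le1/8$ be a power of $2$,
which will be chosen in section \ref{sec:end} depending only on $n$. Constants $C_n$ depend only on
$n$. Constants $C$ may depend on $n,p,q,\rho$, but not on $X$. We assume throughout that
$\varepsilon$ is small in terms of $n,p,q,\rho$.

\subsection{The reference plane}
If $\mu(U)\le R^n$, we take $G=U$ and are done. Otherwise, fix $s\in U$. For $t\in[R,2R]$ we have
$\delta(s,t)\ge2^{-n}\ge\varepsilon^q$. By \eqref{A} and \eqref{mono}, there is an $n$-plane $P$ with
\begin{equation}\label{top}
\int_{B(s,R)}d(y,P)^q\dd\mu(y)\le C\varepsilon^qR^{n+q}.
\end{equation}
After a translation, $0\in P$. Auerbach's lemma and the Hahn--Banach theorem give a basis
$e_1,\dots,e_n$ of $P$ and biorthogonal functionals $e_i^*\in X^*$, all of norm one. Set
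$\pi x:=(e_i^*(x))_{i=1}^n$ and $\iota(u):=\sum u_ie_i$. Then $\|\pi\|\le1$, and $\iota$ is a linear
section with image $P$ and $\|\iota\|\le n$.

Let $Q_0$ be a half-open cube of side length $2R$ that contains $\pi U$. Let $\D_k$, $k\ge0$, be the
nested grids of half-open cubes in $\R^n$ with side length $\ell_k:=2R\rho^k$ and $Q_0\in\D_0$. The
parent of $Q$ is denoted by $\hat Q$. Two cubes \textit{touch} if they belong to the same grid and
their closures meet. In particular, every cube touches itself.

\subsection{Partition of the set $U$}
We define \textit{active} cubes $Q$ and sets $U_Q\subset U\cap\pi^{-1}(Q)$ by recursion. The only
active cube of $\D_0$ is $Q_0$, with
\[
U_{Q_0}:=\{x\in U\mid\|x-\iota(\pi x)\|\le\rho\ell_0\}.
\]
Each set $U_Q$ will come with a section $a$ such that
\begin{equation}\label{slab}
\|Da\|\le n+1\qquad\text{and}\qquad\|x-a(\pi x)\|\le\rho\,\ell(Q)\quad\text{for all }x\in U_Q.
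\end{equation}
In particular, $\diam U_Q\le K\ell(Q)$. An active cube $Q\in\D_k$ is put into exactly one of three
families:
\begin{itemize}
\item $Q\in\F_0$ if $r(s)\ge K\ell_k$ for some $s\in U_Q$;
\item $Q\in\F_1$ if $Q\notin\F_0$ and $U_Q$ is not spread at scale $\ell_k$;
\item $Q\in\cS$ otherwise.
\end{itemize}
For $Q\in\cS\cap\D_k$, pick $s_Q\in U_Q$ and set $B_Q:=B(s_Q,K\ell_k)$ and
$b_Q:=\beta_q(s_Q,K\ell_k)+2^{-k}\varepsilon$. Choose an $n$-plane $P_Q$ with
\begin{equation}\label{PQ}
\int_{B_Q}d(y,P_Q)^q\dd\mu(y)\le b_Q^q(K\ell_k)^{n+q}.
\end{equation}
Let $s\in U_Q$ and $t\in[2K\ell_k,4K\ell_k]$. Then $t\ge r(s)$, $B_Q\subset B(s,t)$ and
$\delta(s,t)\ge(4K)^{-n}\ge\varepsilon^q$. By \eqref{mono}, we obtain
\begin{equation}\label{bQ}
b_Q^p\le CJ_{\varepsilon^q}(s;2K\ell_k,4K\ell_k)+C2^{-kp}\varepsilon^p\le C\varepsilon^p
\qquad\text{for all }s\in U_Q.
\end{equation}
Hence Chebyshev's inequality and Lemma \ref{tilt}, with $W=U_Q$ and $P_1=P_2=P_Q$, show that $P_Q$ is
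the image of a section $a_Q$. We split $\cS$ further:
\begin{itemize}
\item $Q\in\F_3$ if $Q\in\cS$ and $\|Da_Q-\iota\|>1$;
\item $Q$ is \textit{regular} if $Q\in\cS\setminus\F_3$.
\end{itemize}
Only regular cubes are subdivided. For a child $Q'$ of a regular cube $Q\in\D_k$, set
\[
U_{Q'}:=\{x\in U_Q\mid\pi x\in Q',\ \|x-a_Q(\pi x)\|\le\rho\ell_{k+1}\}.
\]
Then \eqref{slab} holds for $Q'$ with $a=a_Q$. Finally,
\begin{itemize}
\item $Q'$ is active if every cube of $\D_k$ that meets $5Q'$ is regular;
\item $Q'\in\F_2$ otherwise.
\end{itemize}
This completes the recursion. The cubes in $\F_0\cup\F_1\cup\F_2\cup\F_3$ are pairwise disjoint
subsets of $Q_0$. Let $\cZ$ be the set of points that lie in $U_Q$ for infinitely many $Q$, and let
\[
G_0:=(U\setminus U_{Q_0})\cup\bigcup_{Q\text{ regular}}\{x\in U_Q\mid\|x-a_Q(\pi x)\|>\rho^2\ell(Q)\}.
\]
By construction, we have
\begin{equation}\label{partition}
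U=G_0\cup\cZ\cup\bigcup_{Q\in\F_0\cup\F_1\cup\F_2\cup\F_3}U_Q.
\end{equation}

\begin{lem}\label{carleson}
We have $\sum_{Q\in\cS}b_Q^p|Q|\le C\varepsilon^pR^n$ and $\mu(G_0)\le C\varepsilon^pR^n$.
\end{lem}
\begin{proof}
Consider finitely many nested cubes of $\cS$. A point $s\in U_Q$ for the smallest one can be used in
\eqref{bQ} for all of them. The intervals $[2K\ell_k,4K\ell_k]$ are disjoint, so \eqref{A} gives
$\sum_{Q\in\cS}b_Q^p\one_Q\le C\varepsilon^p$ on $Q_0$. Integrating yields the first estimate.

By \eqref{vertical}, \eqref{top}, \eqref{PQ} and Chebyshev's inequality,
$\mu(G_0)\le C\varepsilon^qR^n+C\sum_{Q\in\cS}b_Q^q|Q|$. The second estimate follows since $q\ge p$
and $\varepsilon,b_Q\le1$.
\end{proof}

\subsection{$\cZ$ lies on a Lipschitz graph}
\begin{lem}\label{neighbours}
\textup{(i)} If the active cubes $Q,\tilde Q$ touch, then $\diam(U_Q\cup U_{\tilde Q})\le K\ell(Q)$.

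\textup{(ii)} Let $Q,\tilde Q\in\cS$, where $\tilde Q$ touches $Q$ or is the parent of $Q$. Then, for
all $u\in\R^n$,
\[
\|Da_Q-Da_{\tilde Q}\|\le C(b_Q+b_{\tilde Q}),\qquad
\|a_Q(u)-a_{\tilde Q}(u)\|\le C(b_Q+b_{\tilde Q})\big(\ell(Q)+d(u,Q)\big).
\]
\end{lem}
\begin{proof}
If $U_Q\subset B_{\tilde Q}$, then (ii) follows from \eqref{PQ}, Chebyshev's inequality and Lemma
\ref{tilt} with $W=U_Q$, $b_1=Cb_Q$ and $b_2=Cb_{\tilde Q}$. This inclusion is clear for the parent.
For touching cubes, it follows from (i) for the same generation.

We prove (i) by induction on the generation $k$. The case $k=0$ is clear. For $k\ge1$, the parents
of $Q$ and $\tilde Q$ are regular and touch. By (ii) for generation $k-1$, their sections differ by
at most $C\varepsilon\ell_{k-1}\le\ell_k$ on $Q\cup\tilde Q$. For $x\in U_Q$ and
$\tilde x\in U_{\tilde Q}$, we have $|\pi x-\pi\tilde x|\le2\ell_k$, so \eqref{slab} gives
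\[
\|x-\tilde x\|\le2\rho\ell_k+2(n+1)\ell_k+\ell_k\le K\ell_k.\qedhere
\]
\end{proof}

\begin{lem}\label{Z}
We have $r=0$ on $\cZ$, and $\|x-y\|\le K\rho^{-1}|\pi x-\pi y|$ for all $x,y\in\overline\cZ$.
\end{lem}
\begin{proof}
A point of $\cZ$ belongs to $U_Q$ for a regular cube $Q$ of each generation, so $r<K\ell_k$ there
for all $k$. Let $x\ne y$ be in $\cZ$. Their cubes touch in generation $0$, but by Lemma
\ref{neighbours} (i) not in all generations. Let $k+1$ be the first generation in which they do not
touch. Then $\|x-y\|\le K\ell_k$ and $|\pi x-\pi y|\ge\ell_{k+1}$. The inequality passes to the
closure.
\end{proof}

\subsection{Construction of the functions $A_k$}
For $Q\in\D_k$, let $\phi_Q$ be the convolution of $\one_Q$ with a standard mollifier supported in
$\{|u|\le\ell_{k+1}\}$. These functions form a partition of unity for each $k$. They satisfy
$\supp\phi_Q\subset2Q$ and $|D^j\phi_Q|\le C\ell_k^{-j}$ for $j\le2$. Define $A_{-1}:=\iota$ and
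\[
g_Q:=\phi_Q\,(a_Q-A_{k-1})\quad\text{for }Q\in\cS\cap\D_k,\qquad
A_k:=A_{k-1}+\sum_{Q\in\cS\cap\D_k}g_Q.
\]

\begin{lem}\label{gQ}
There are numbers $c_Q$, $Q\in\cS$, with $\sum_{Q\in\cS}c_Q^p|Q|\le C\varepsilon^pR^n$ such that
$\|\partial_ig_Q\|\le c_Q$ and $\Lip(\partial_ig_Q)\le c_Q/\ell(Q)$ for $i=1,\dots,n$.
\end{lem}
\begin{proof}
Let $Q\in\cS\cap\D_k$ with $k\ge1$. If $\tilde Q\in\D_{k-1}$ and $\phi_{\tilde Q}$ does not vanish
identically on $2Q$, then $\tilde Q$ meets $5Q$. So $\tilde Q$ touches $\hat Q$, and it is regular
because $Q$ is active. Summing over these cubes, we have $\sum\phi_{\tilde Q}=1$ and
$A_{k-1}=\sum\phi_{\tilde Q}a_{\tilde Q}$ on $2Q$. Therefore
\[
g_Q=\sum_{\tilde Q}\phi_Q\phi_{\tilde Q}\big((a_Q-a_{\hat Q})+(a_{\hat Q}-a_{\tilde Q})\big).
\]
By Lemma \ref{neighbours} (ii) and the product rule, we can take $c_Q:=C(b_Q+\sum b_{\tilde Q})$, where
the sum runs over the at most $3^n$ cubes of $\cS$ that touch $\hat Q$.

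If $Q_0\in\cS$, we compare $P_{Q_0}$ with $P$ by \eqref{top}, \eqref{PQ} and Lemma \ref{tilt}. This
shows that we can take $c_{Q_0}:=C\varepsilon$. The bound for the sum follows from Lemma
\ref{carleson}.
\end{proof}

\section{The part to be covered again is small}\label{sec:small}
\subsection{$\F_2$ is small}
\begin{lem}\label{F2}
We have $\sum_{Q\in\F_2}|Q|\le C_n\rho R^n$.
\end{lem}
\begin{proof}
Call a cube of $(\F_0\cup\F_1\cup\F_3)\cap\D_j$ an \textit{obstacle} of generation $j$, and call
$\R^n\setminus Q_0$ an obstacle of generation $0$. We claim that every $Q\in\F_2\cap\D_k$ is
contained in the $3(\ell_{j+1}+\dots+\ell_k)$-neighbourhood of an obstacle of some generation $j<k$.

Indeed, all points of $Q$ lie within $3\ell_k$ of a cube of $\D_{k-1}$ that is not regular. Such a
cube is contained in an obstacle, or in a cube of $\F_2$, of generation at most $k-1$. So the claim
follows by induction on $k$.

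As $Q$ is disjoint from all obstacles, it lies within $6\rho\ell_j$ of the boundary of an obstacle of
generation $j$. This layer has volume at most $C_n\rho\ell_j^n$. The sum of $\ell_j^n$ over all
obstacles is at most $2|Q_0|$, and the cubes of $\F_2$ are disjoint.
\end{proof}

\subsection{$\F_3$ is small}
This is the only step in which the geometry of $X$ is used.

\begin{lem}\label{F3}
We have $\sum_{Q\in\F_3}|Q|\le CT^p\varepsilon^pR^n$.
\end{lem}
\begin{proof}
Let $Q\in\F_3\cap\D_k$ and $N\ge k$. All other cubes $Q'\in\cS$ of generation at least $k$ are
disjoint from $Q$, so $\phi_{Q'}=0$ on $\frac12Q$. Since $\phi_Q=1$ there, we get $A_N=a_Q$ on
$\frac12Q$. Hence
\[
\sum_{i=1}^n\|\partial_i(A_N-\iota)\|\ge\|Da_Q-\iota\|>1\qquad\text{in the interior of }\tfrac12Q.
\]
On the other hand, $\partial_i(A_N-\iota)$ is a finite sum of functions $\partial_ig_{Q'}$. These are
supported in $2Q'$, and they have integral zero because they are derivatives. Lemma \ref{LP} and
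Lemma \ref{gQ} give
\[
\int_{\R^n}\|\partial_i(A_N-\iota)\|^p\dd u\le CT^p\varepsilon^pR^n.
\]
Apply Chebyshev's inequality and let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{crucial}}\label{sec:end}
Let $Q\in\F_1$. There is a hyperplane $H$ such that
$G_Q:=\{x\in U_Q\mid d(\pi x,H)>\rho\ell(Q)\}$ satisfies $\mu(G_Q)\le|Q|$. The children $Q'$ of $Q$
that meet the closed $\rho\ell(Q)$-neighbourhood of $H$ have total volume at most $C_n\rho|Q|$. The sets
$U_{Q'}:=U_Q\cap\pi^{-1}(Q')$ cover $U_Q\setminus G_Q$, and \eqref{slab} gives
$\diam U_{Q'}\le(n+3)\ell(Q')$. Let $\F_1'$ be the family of all these children, for all $Q\in\F_1$.

Set $G:=G_0\cup\bigcup_{Q\in\F_1}G_Q$ and $\F:=\F_1'\cup\F_2\cup\F_3$. By \eqref{partition}, $U$ is
covered by $G$, $\cZ$ and the sets $U_Q$ with $Q\in\F_0\cup\F$. Lemmas \ref{F2} and \ref{F3} yield
\[
\sum_{Q\in\F}(K\ell(Q))^n\le(C_n\rho+CT^p\varepsilon^p)R^n.
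\]
We first choose $\rho=\rho(n)$ and then $\varepsilon=c(n,p,q)/T$ so small that the right hand side is
at most $R^n/2$ and that Lemma \ref{carleson} gives $\mu(G_0)\le R^n$. Then
$\mu(G)\le(1+2^n)R^n$, which is (a). Lemma \ref{Z} gives (b).

Let $Q\in\F_0\cup\F$. We have $\diam U_Q\le K\ell(Q)$. Also $r\le K\rho^{-1}\ell(Q)$ on $U_Q$, since
either $Q=Q_0$ or the parent of $Q$ is active and not in $\F_0$. If some $s\in U_Q$ satisfies
$r(s)\ge K\ell(Q)$, we cover $U_Q$ by the single ball $B(s,r(s))$. The cubes in $\F_0\cup\F$ are
disjoint, so these balls satisfy $\sum r(s)^n\le(K/\rho)^n|Q_0|$, which is (c). All remaining cubes
belong to $\F$. Their sets $U_Q$, with the numbers $K\ell(Q)$, satisfy (d). \qed

\section{The exponent cannot be improved}\label{sec:example}
We prove Theorem \ref{example}. Here $p>1$. Let $Y\subset X$ be a closed subspace of codimension $n$.
Then $Y$ does not have martingale type $p$. For $p\le2$ this is because $\R^n$ has it, and for $p>2$
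because $Y\ne\{0\}$. The statement is invariant under isomorphisms, so we may assume that
$X=\R\times Y\times\R^{n-1}$ with the maximum of the norms.

For a compact set $\Sigma\subset\R$ and a continuous map $F:\Sigma\to Y$, let $b_F(u,t)$ be the number
$\beta_\infty$ of the graph of $F$ in $\R\times Y$, taken with respect to lines, at the point
$(u,F(u))$ and the scale $t$. Set
\[
I(F):=\int_\Sigma\int_0^\infty b_F(u,t)^p\frac{\dd t}t\dd u .
\]
Dilating the graph by a factor $\lambda$ multiplies $I(F)$ by $\lambda$.

The building block is a graph that becomes steep at little cost and is then broken into horizontal
steps.

\begin{lem}\label{model}
For all $\sigma,\eta\in(0,1)$, there are a finite union $\Sigma\subset[0,1]$ of disjoint closed
intervals of a common length $h\le\eta$ and a map $F:\Sigma\to Y$, constant on each interval, such that
$|\Sigma|\ge1-\sigma$, $\|F\|\le\eta$ and $I(F)\le\sigma$. Moreover, distinct segments of the graph are
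at distance at least $h/\sigma$ from each other.
\end{lem}
\begin{proof}
Let $L\ge1/\sigma$ be large and $\tau>0$ be small. Lemma \ref{bad} gives a dyadic martingale in $Y$ with
$\sum\|d_k\|^p\le\tau$ and $|\{\|f_N\|\ge L\}|\ge1-\sigma/4$. Extend it $1$-periodically and set
$g_k(u):=\int_0^ud_k$ and $g:=\sum_kg_k$. These functions are $1$-periodic, and
$\|g_k\|\le2^{-k}\|d_k\|$ pointwise. Define
\[
\gamma_g(u,t):=t^{-1}\inf_{a\text{ affine}}\ \sup_{|v-u|\le t}\|g(v)-a(v)\|,
\]
so that $\gamma_g\le\sum_k\gamma_{g_k}$. If $t\ge2^{-k}$, the choice $a=0$ gives
\[
\gamma_{g_k}(u,t)^p\le(2^kt)^{-p}\,2^k\int_{u-2t}^{u+2t}\|d_k\|^p.
\]
If $t<2^{-k}$, then $\gamma_{g_k}(u,t)\le\sup_{|v-u|\le t}\|d_k(v)\|$, and $\gamma_{g_k}(u,t)=0$ unless
$u$ lies within $t$ of $2^{-k}\mathbb Z$. Together, these estimates show that
\[
\int_0^1\gamma_{g_k}(u,t)^p\dd u\le C\min\{2^kt,(2^kt)^{1-p}\}\,\|d_k\|_{L^p}^p.
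\]
Since $p>1$, the inequalities of Minkowski and Young yield
\begin{equation}\label{gamma}
\int_0^1\int_0^\infty\gamma_g(u,t)^p\frac{\dd t}t\dd u\le C(p)\tau.
\end{equation}
Replace $g$ by $g(m\,\cdot)/m$ with a large integer $m$. This changes neither the integral in
\eqref{gamma} nor the distribution of $g'$, and it achieves $\|g\|\le\eta$.

Choose finitely many disjoint closed intervals in $[0,1]$, of total length at least $1-\sigma/2$, on each
of which $g$ is affine with $\|g'\|\ge L$. Let $t_*>0$ be smaller than their mutual distances. For
small $w>0$, set $h:=(1-\sigma/4)w$. Let $\Sigma$ be the union of all intervals $[iw,iw+h]$, $i\in\mathbb Z$,
that are contained in one of the chosen intervals, and let $F:=g(iw)$ on $[iw,iw+h]$. If $w$ is small,
then $h\le\eta$, $|\Sigma|\ge1-\sigma$ and $Lw<t_*$. Distinct segments are then at least
$Lw\ge h/\sigma$ apart.

For $t\ge t_*$, we have $b_F(u,t)\le\gamma_g(u,t)+w\Lip(g)/t$. For $t<t_*$, the ball meets the graph only
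above one of the chosen intervals. That part of the graph lies within $w$ of a line, so
$b_F(u,t)\le w/t$. For $t<Lw$, the ball meets only one segment, so $b_F(u,t)=0$. Hence
\[
I(F)\le C(p)\big(\tau+(w\Lip(g)/t_*)^p+L^{-p}\big).
\]
This is at most $\sigma$ if we first choose $\tau$ and $L$ and then $w$ suitably.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Start with $\Sigma_0:=[0,1]$, $F_0:=0$ and $t_0:=1/4$. For $i\ge1$, apply Lemma \ref{model} with
$\sigma=2^{-i-1}$ and $\eta=4^{-i}t_{i-1}$. Replace every segment of the graph of $F_{i-1}$ by the
image of this model under the homothety or translation that maps $[0,1]\times\{0\}$ onto the segment and
preserves its orientation. The result is the graph of a map $F_i:\Sigma_i\to Y$. Choose
$t_i\in(0,t_{i-1})$ such that $3t_i$ is smaller than the lengths of the intervals of $\Sigma_i$ and their
mutual distances.

On $\Sigma:=\bigcap\Sigma_i$, the maps $F_i$ converge uniformly to a continuous map $F$ with
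$\|F-F_i\|\le4^{-i}t_i$. At least half of each interval of $\Sigma_i$ belongs to $\Sigma$. For
$t\in[t_i,t_{i-1}]$, we have
\[
b_F(u,t)\le3b_{F_i}(u,3t)+4^{-i}t_i/t,
\]
and the ball that occurs in $b_{F_i}(u,3t)$ meets only one copy of the $i$-th model. For $t\ge t_0$, we
have $b_F(u,t)\le1/t$. It follows that $I(F)\le C+C\sum_i(2^{-i-1}+4^{-ip})<\infty$.

Let $E$ be the product of the graph of $F$ with $[0,1]^{n-1}$. Let $\mu$ be the image on $E$ of Lebesgue
measure on $\Sigma\times[0,1]^{n-1}$. Then $\mu(E)\ge1/2$, $\mu(B(x,t))\le(2t)^n$, and
\[
\int\int_0^\infty\beta_\infty^E(x,t)^p\frac{\dd t}t\dd\mu(x)\le I(F)<\infty.
\]
Let $x\in E$ lie above an interval of $\Sigma_i$, $i\ge1$, and let $h\le4^{-i}t_{i-1}$ be its length. Since
$\|F-F_i\|\le h/3$, we have $\mu(B(x,h))\ge h^n/2$. The corresponding segment of the graph of $F_i$ is at
distance at least $2^{i+1}h$ from all the others. Within one copy this holds by Lemma \ref{model}, and
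for different copies by the choice of $t_{i-1}$. So $B(x,2^ih)$ meets $E$ only above this interval, and
$\delta(x,2^ih)\le2^{n-1-i}$. As $2^ih\to0$, we conclude that
\[
\tfrac12\le\Theta^*(x)\le2^n\qquad\text{and}\qquad\Theta_*(x)=0\qquad\text{for all }x\in E.
\]
By the first statement, $\mu$ is comparable to $\cH^n|_E$ \cite[2.10.19]{Federer}. By Kirchheim's theorem
\cite{Kirchheim}, an $n$-rectifiable Borel set of finite $\cH^n$-measure in a metric space has
Hausdorff density one at $\cH^n$-almost all of its points. So the second statement shows that $E$ has no
$n$-rectifiable subset of positive measure.
\end{proof}

\appendix
\section{A density lemma}
\begin{lem}\label{density}
Let $a,R_0>0$ and let $\Theta^*>a$ on $S$. Suppose that $\mu(U)\le\frac1210^{-n}aR^n$ whenever
$U\subset S$ and $\diam U\le R\le R_0$, $R>0$. Then $\mu(S)=0$.
\end{lem}
\begin{proof}
Let $O\supset S$ be open. Every $x\in S$ is the centre of a ball $B(x,t)\subset O$ with $10t\le R_0$ and
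$\mu(B(x,t))>at^n$. By the $5r$-covering lemma, there are disjoint balls $B(x_i,t_i)$ among them such
that the balls $B(x_i,5t_i)$ cover $S$. Hence $\mu(S)\le\frac12\sum at_i^n\le\frac12\mu(O)$. Taking the
infimum over $O$ gives $\mu(S)\le\frac12\mu(S)$.
\end{proof}

\section{Two statements on martingale type}
The first lemma takes the place of the Littlewood--Paley theorem in \cite{Leger,Meurer}.

\begin{lem}\label{LP}
Let $X$ have martingale type $p$ with constant $T$. For finitely many dyadic subcubes $Q$ of a cube
$Q_0$, let $h_Q:\R^n\to X$ be supported in $2Q$ with $\int h_Q=0$, $\|h_Q\|\le c_Q$ and
$\Lip(h_Q)\le c_Q/\ell(Q)$. Then
\[
\Big\|\sum_Qh_Q\Big\|_{L^p}^p\le C(n,p)\,T^p\sum_Qc_Q^p|Q|.
\]
\end{lem}
\begin{proof}
For $p=1$ this is the triangle inequality. Let $p>1$ and, after scaling, $Q_0=[0,1)^n$. Let $H_k$ and
$\alpha_k^p$ be the sums of $h_Q$ and of $c_Q^p|Q|$ over the cubes with side length $2^{-k}$. Let $E_j$
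denote averaging over the dyadic cubes of $\R^n$ with side length $2^{-j}$. The cubes $2Q$ of one size have
bounded overlap, so the Lipschitz bounds give
\[
\|H_k-E_jH_k\|_{L^p}\le C2^{k-j}\alpha_k\qquad\text{for }j\ge k.
\]
Now let $j\le k$ and let $W$ be a dyadic cube with side length $2^{-j}$. Only the cubes $Q$ for which
$2Q$ meets $\partial W$ contribute to $\int_WH_k$. Their total volume is at most $C2^{j-k}|W|$. By
H\"older's inequality,
\[
|W|\,\Big\|\frac1{|W|}\int_WH_k\Big\|^p\le C2^{(j-k)(p-1)}\sum_{2Q\cap\partial W\ne\emptyset}c_Q^p|Q|.
\]
Summing over $W$ gives $\|E_jH_k\|_{L^p}\le C2^{(j-k)(1-1/p)}\alpha_k$. Set $\Delta_0:=E_0$,
$\Delta_j:=E_j-E_{j-1}$ and $H:=\sum_kH_k$. We have shown that
\[
\|\Delta_jH\|_{L^p}\le C\sum_k2^{-|j-k|(1-1/p)}\alpha_k.
\]
By Young's inequality, $\sum_j\|\Delta_jH\|_{L^p}^p\le C\sum_k\alpha_k^p$.

On each unit cube, bisect the coordinates one at a time. This embeds $(E_jH-E_0H)_j$ in a dyadic
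martingale in which $\Delta_jH$ is split into $n$ differences, each with $L^p$-norm at most twice that
of $\Delta_jH$. Since $E_jH\to H$ in $L^p$, we get $\|H\|_{L^p}^p\le CT^p\sum_j\|\Delta_jH\|_{L^p}^p$.
\end{proof}

The second lemma is an application of Burkholder's good-$\lambda$ method \cite{Burkholder}.

\begin{lem}\label{bad}
Suppose that $Y$ does not have martingale type $p$. Then, for all $\tau,\sigma,L>0$, there is a dyadic
martingale in $Y$ with $\sum_k\|d_k\|^p\le\tau$ everywhere and $|\{\|f_N\|\ge L\}|\ge1-\sigma$.
\end{lem}
\begin{proof}
Write $f^*:=\max_k\|f_k\|$ and $V(f):=(\sum_k\|d_k\|^p)^{1/p}$. We claim that for every $\kappa\in(0,1]$
there is a dyadic martingale with $V(f)\le\kappa$ everywhere and $|\{f^*>1\}|>1/2$.

Suppose that this fails for some $\kappa$. Restart a martingale each time it has moved by more than $1$.
This shows that $V(f)\le\kappa$ implies $|\{f^*>2j\}|\le2^{-j}$ for all $j\in\mathbb N$. Now let $f$ be an
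arbitrary dyadic martingale, $\lambda>0$ and $0<\eta\le1$. Start $f$ when its norm first exceeds
$\lambda$, and stop it just before the partial sums of $V(f)^p$ exceed $(\eta\lambda)^p$. The latter is a
stopping time, because $\|d_k\|$ is constant on the dyadic intervals of generation $k-1$. Applying the
previous bound to this martingale, multiplied by $\kappa/(\eta\lambda)$, we get
\[
|\{f^*>3\lambda,\ V(f)\le\eta\lambda\}|\le2^{-\lfloor\kappa/(2\eta)\rfloor}\,|\{f^*>\lambda\}|.
\]
Integrate against $\lambda^{p-1}\dd\lambda$ with $\eta$ small. This gives
$\|f^*\|_{L^p}\le C\|V(f)\|_{L^p}$, so $Y$ has martingale type $p$, a contradiction. The claim follows.

Choose $m\ge1$ with $2^{-m}\le\sigma$. By the claim and scaling, there is a dyadic martingale with
$V(f)^p\le\tau/m$ and $|\{f^*>2L\}|>1/2$. Run $m$ independent copies of it in succession, and stop the sum
as soon as its norm is at least $L$. If the sum has not stopped when a copy begins, then it stops during
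that copy with conditional probability greater than $1/2$. So the stopped sum has the required
properties.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AT} J. Azzam and X. Tolsa, \textit{Characterization of $n$-rectifiability in terms of Jones'
square function: Part II}, Geom. Funct. Anal. \textbf{25} (2015), 1371--1412.
\bibitem{BM} M. Badger and S. McCurdy, \textit{Subsets of rectifiable curves in Banach spaces I: sharp
exponents in traveling salesman theorems}, Illinois J. Math. \textbf{67} (2023).
\bibitem{BCL} K. Ball, E. A. Carlen and E. H. Lieb, \textit{Sharp uniform convexity and smoothness
inequalities for trace norms}, Invent. Math. \textbf{115} (1994), 463--482.
\bibitem{Burkholder} D. L. Burkholder, \textit{Distribution function inequalities for martingales},
Ann. Probab. \textbf{1} (1973), 19--42.
\bibitem{DS} G. David and S. Semmes, \textit{Singular integrals and rectifiable sets in $\R^n$: Beyond
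Lipschitz graphs}, Ast\'erisque \textbf{193} (1991).
\bibitem{ENV1} N. Edelen, A. Naber and D. Valtorta, \textit{Quantitative Reifenberg theorem for
measures}, arXiv:1612.08052.
\bibitem{ENV2} N. Edelen, A. Naber and D. Valtorta, \textit{Effective Reifenberg theorems in Hilbert and
Banach spaces}, Math. Ann. \textbf{374} (2019), 1139--1218.
\bibitem{Federer} H. Federer, \textit{Geometric measure theory}, Springer, New York, 1969.
\bibitem{Hah} I. Hahlomaa, \textit{Menger curvature and rectifiability in metric spaces}, Adv. Math.
\textbf{219} (2008), 1894--1915.
\bibitem{HN} T. Hyt\"onen and A. Naor, \textit{Heat flow and quantitative differentiation}, J. Eur. Math.
Soc. \textbf{21} (2019), 3415--3466.
\bibitem{Jones} P. W. Jones, \textit{Rectifiable sets and the traveling salesman problem}, Invent. Math.
\textbf{102} (1990), 1--15.
\bibitem{Kirchheim} B. Kirchheim, \textit{Rectifiable metric spaces: local structure and regularity of the
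Hausdorff measure}, Proc. Amer. Math. Soc. \textbf{121} (1994), 113--123.
\bibitem{Leger} J. C. L\'eger, \textit{Menger curvature and rectifiability}, Ann. of Math. (2)
\textbf{149} (1999), 831--869.
\bibitem{LW} G. Lerman and J. T. Whitehouse, \textit{High-dimensional Menger-type curvatures II:
$d$-separation and a menagerie of curvatures}, Constr. Approx. \textbf{30} (2009), 325--360.
\bibitem{Meurer} M. Meurer, \textit{Integral Menger curvature and rectifiability of $n$-dimensional Borel
sets in Euclidean $N$-space}, Trans. Amer. Math. Soc. \textbf{370} (2018), 1185--1250.
\bibitem{NV} A. Naber and D. Valtorta, \textit{Rectifiable-Reifenberg and the regularity of stationary and
minimizing harmonic maps}, Ann. of Math. (2) \textbf{185} (2017), 131--227.
\bibitem{Pisier} G. Pisier, \textit{Martingales with values in uniformly convex spaces}, Israel J. Math.
\textbf{20} (1975), 326--350.
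\bibitem{Xu} Q. Xu, \textit{Littlewood--Paley theory for functions with values in uniformly convex
spaces}, J. Reine Angew. Math. \textbf{504} (1998), 195--226.
\end{thebibliography}
\end{document}
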